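\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cytrm}{\mathrm{CyTRM}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\title[Infinite cycles on transient transitive graphs]{Infinite cycles on all transient transitive graphs,\\ and infinite loops in high dimension}
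\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the random stirring process on any transient vertex-transitive graph has infinite cycles at all sufficiently large times. This is the existence statement in a conjecture of T\'oth, which was known for regular trees and for $\Z^d$ with $d\ge5$. We also treat the random loop model with crosses and double bars, in which infinite loops had been found only on trees. On $\Z^d$ in high dimension, we show that they exist for every mixture of crosses and double bars and for every $T\ge(1+\varepsilon)/(2d)$. This threshold is asymptotically sharp.
\end{abstract}

\maketitle

\section{Introduction}

In Feynman's picture \cite{Fey53}, a gas of bosons at inverse temperature $T$ is a family of trajectories of duration $T$ whose end points are a rearrangement of their starting points. When the gas is hot, almost every trajectory closes on itself. When it is cold, the trajectories should join into cycles of unbounded length, provided that space has dimension at least three. The dimension matters because a long chain of trajectories resembles a random walk, and it can avoid closing only if that walk is transient.

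The simplest lattice version of this picture is Harris's random stirring process \cite{Har72}. One particle sits at each vertex of a graph, and the two particles on each edge are exchanged at rate one. After time $T$ they have been rearranged by a random permutation $\sigma_T$. T\'oth \cite{Tot93} expressed the magnetisation of the quantum Heisenberg ferromagnet through the cycles of a reweighted form of $\sigma_T$. He conjectured that on a transient graph, such as $\Z^d$ with $d\ge3$, infinite cycles are present once $T$ passes a critical value; see \cite{HH19}. The antiferromagnet has a similar representation \cite{AN94}, and Ueltschi \cite{Uel13} combined the two in a model of random loops with a parameter $u\in[0,1]$. Stirring is the case $u=1$.

Most results on infinite graphs concern trees. Infinite cycles were found there by Angel \cite{Ang03} and Hammond \cite{Ham13}, and a critical point by Hammond \cite{Ham15}. For general $u$, Bj\"ornberg and Ueltschi \cite{BU18} located the transition on trees of high degree, and Hammond and Hegde \cite{HH19} showed that infinite loops persist at all later times. See \cite{BELR21,KLM26} for further developments. Long cycles or loops are also known on some finite graphs of mean-field type \cite{Sch05,Pou22,Kli26}, and a general lower bound on the threshold is given in \cite{Muh21}. The work closest to ours is that of Elboim and Sly \cite{ES22}. They proved that $\sigma_T$ has infinite cycles on $\Z^d$, $d\ge5$, for large $T$, by coupling a cycle with Brownian motion. Their method was adapted to the Lorentz mirror model, on finite time scales, in \cite{EGH25}.

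In this article we show that infinite cycles exist at all large times on every transient transitive graph. We also carry the transience theorem of \cite{HH19}, for all $u$, from trees to high-dimensional lattices.

\subsection{The Cyclic Time Random Meander and its Loops}

All graphs $G=(V,E)$ are infinite and connected, with maximum degree $\Delta<\infty$. Above each vertex stands a \emph{pole}, a circle of circumference $T$. Each edge carries an independent rate one Poisson process of heights. At each such height a \emph{bridge} joins the two poles, meeting them at its two \emph{feet}. A bridge is a \emph{cross} with probability $u$ and a \emph{double bar} otherwise.

The cyclic time random meander $\cytrm(u,T)$ travels along a pole at unit speed. On reaching a foot it moves to the other foot, keeping its vertical direction at a cross and reversing it at a double bar. Its trajectories are the \emph{loops}. When $u=1$, they correspond to the cycles of $\sigma_T$. We call the meander \emph{transient} if the loop through a given point is infinite with positive probability, and \emph{recurrent} otherwise. The existence of an infinite loop is a tail event, so in the transient case one exists almost surely.

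\subsection{Main result}

\begin{theorem}\label{t.main}
\begin{enumerate}
\item Let $G$ be a vertex-transitive graph on which simple random walk is transient. There exists $T_0$ such that, for every $T\ge T_0$, the permutation $\sigma_T$ almost surely has an infinite cycle.
\item For each $\varepsilon>0$ there exists $d(\varepsilon)$ such that the following holds on $\Z^d$ for all $d\ge d(\varepsilon)$ and all $u\in[0,1]$: $\cytrm(u,T)$ is transient for every $T\ge(1+\varepsilon)/(2d)$, and recurrent for every $T\le1/(2d)$.
\item Let $G$ be any nonamenable graph of bounded degree. There exist $u_0<1$ and $T_0$ such that $\cytrm(u,T)$ is transient whenever $u\ge u_0$ and $T\ge T_0$.
\end{enumerate}
\end{theorem}

Part (1) needs some hypothesis beyond transience, since on a transient tree of polynomial growth the edges that carry bridges never percolate. We do not prove that the transition occurs at a single value of $T$, nor that all cycles are finite on recurrent graphs.

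\subsection{Method of proof: two arguments for two kinds of graph}

Let $p_y(v,w)$ be the heat kernel of the walk that crosses each edge at rate $1/\Delta$, and let $\cE_G(g)=\Delta^{-1}\sum_{\{v,w\}\in E}(g(v)-g(w))^2$. Fix $d_0=10^6$, a value that we have not optimised. We consider the Sobolev inequality
\begin{equation}\label{e.sob}
\|g\|_{2d_0/(d_0-2)}^2\le S\,\cE_G(g),\qquad g\in\ell^2(V).
\end{equation}
By \cite{Var85} it is equivalent to the bound $\sup p_y\le S'y^{-d_0/2}$ for all $y>0$, and each of $S,S'$ is controlled by the other.

\medskip\noindent{\bf I: High dimension.} Under \eqref{e.sob}, a loop very rarely meets its distant past. Between such meetings it is a Markov chain with finite memory, and this chain inherits a Nash inequality from $G$. No symmetry or bound on volume growth is needed, and the constants are uniform in the degree.

\medskip\noindent{\bf II: Polynomial growth.} In dimension three, a loop meets its past on every scale. We therefore add the bridges in stages, and at each stage study the network formed by the contacts between long pieces of loop. We show that this network becomes better connected from one stage to the next.

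\medskip
A similar division was used for percolation in \cite{DGRSY20}. The first two parts of the next result come from argument I, and the third from argument II.

\begin{prop}\label{p.three}
\begin{enumerate}
\item If $G$ satisfies \eqref{e.sob}, there exist $u_0<1$ and $T_0$ such that $\cytrm(u,T)$ is transient whenever $u\ge u_0$ and $T\ge T_0$.
\item Given $S$ and $\varepsilon>0$, there exists $\Delta_0$ such that, if $G$ is regular of degree $\Delta\ge\Delta_0$ and satisfies \eqref{e.sob}, then $\cytrm(u,T)$ is transient for all $u\in[0,1]$ and $T\ge(1+\varepsilon)/\Delta$.
\item If $G$ is transitive and its balls satisfy $|B(r)|\asymp r^d$ with $d\ge3$, then $\cytrm(1,T)$ is transient for all large $T$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t.main}]
By the theorems of Gromov and Trofimov, a transitive graph either has $|B(r)|\asymp r^d$ for an integer $d$, or grows faster than every polynomial; see \cite[Section 5]{Woe00}. In the first case transience forces $d\ge3$, and Proposition \ref{p.three} (3) applies. In the second, the graph satisfies the isoperimetric inequality of every dimension, hence \eqref{e.sob} \cite[Sections 4, 5 and 14]{Woe00}, and Proposition \ref{p.three} (1) applies. This proves (1). On a nonamenable graph $\|g\|_2^2\le C\cE_G(g)$, so \eqref{e.sob} holds and (3) follows.

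On $\Z^d$ we have $\sup p_y=(\E e^{-y\chi/d})^d$, where $\chi=1-\cos\vartheta$ and $\vartheta$ is a uniform angle. By Jensen's inequality this decreases with $d$. Thus \eqref{e.sob} holds with one constant for all $d\ge d_0$, and Proposition \ref{p.three} (2) gives the transience in (2). If $T\le1/(2d)$, the edges that carry bridges form a subcritical percolation.
\end{proof}

We end this section with conventions and a lemma used in both arguments.

\begin{notation}
We multiply heights by $\Delta$. Poles then have length $\beta=\Delta T$, and each edge has rate $1/\Delta$. The bridges form a Poisson process $\omega$, whose intensity is denoted by $\nu$. For a subset $A$ of the poles, $|A|$ is its length and $R(A)$ is the set of possible bridges that \emph{touch} $A$, meaning that they have a foot in it. Thus $\nu(R(A))\le|A|$. We use without comment that, when a Poisson process is revealed adaptively, it remains Poisson on the unrevealed region.
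\end{notation}

\begin{lemma}\label{l.two}
Let $u=1$, and let the bridges have intensity $\alpha\nu$ with $\alpha\in[\frac12,1]$. Start two meanders upwards from the same height on different poles. The probability that they are on adjacent poles after rising by $y<\beta$ is at most $4\Delta\sup p_{y/2}$.
\end{lemma}

\begin{proof}
Symmetric exclusion from a deterministic state is negatively correlated \cite[Chapter VIII]{Lig85}. Two given vertices $v,w$ are therefore both occupied with probability at most $\rho(v)\rho(w)$, where the occupation probabilities satisfy $\sum\rho=2$ and $\rho\le2\sup p_{y/2}$. Now sum over edges.
\end{proof}

\section{Transience in high dimension}\label{s.high}

\subsection{Outline of Proof}

A finite loop is an example of a \emph{circuit}, a closed path made of at most two pieces of loop. We prove by induction on scales that long circuits are rare.

Suppose that circuits with about $n$ steps are rare. Lemma \ref{l.resample} shows that a much longer path contains only boundedly many unrelated instances of them, except with very small probability. We deduce that a long circuit contains a \emph{free stretch}, along which no interaction has range greater than $n$. On a free stretch the meander is dominated by a Markov chain with memory of order $n$. To make this domination exact, we record near misses by means of an independent family of \emph{ghost} bridges.

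The chain partly forgets its history at \emph{open} places, where a fresh meander would probably avoid the recent past. These play the part of the useful bridges of \cite{Ham13,HH19} and the relaxed times of \cite{ES22}. They yield a Nash inequality (Lemma \ref{l.nash}), which makes it very unlikely that a free stretch leads back to the rest of the circuit. The same induction shows that open places are plentiful.

\subsection{Proofs}

Throughout this section $G$ satisfies \eqref{e.sob}. Taking $g$ to be the indicator of a vertex shows that every degree is at least $\Delta/S$, so $\nu(R(A))\ge|A|/(2S)$. Constants may depend on $S$ and on the number $c_0$ introduced below.

\begin{defn}[Trails, arcs and circuits]
The feet of the bridges cut the poles into closed \emph{segments}. Consider a sequence $z_0,I_1,z_1,\dots,I_k,z_k$ in which the $I_i$ are distinct segments and $I_i$ is directed from a foot of the bridge $z_{i-1}$ to a foot of $z_i$. It has $k$ \emph{steps}. The passage from $I_i$ to $I_{i+1}$ is a \emph{corner} if it is not the one that the meander would make. A \emph{trail} is such a sequence with at most two corners, and an \emph{arc} is one with none. A \emph{circuit} is a sequence with $z_k=z_0$, read cyclically, with at most two corners in all. The \emph{trace} consists of the segments and all feet of the $z_i$.
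\end{defn}

Let $\P^z$ be the law of $\omega$ with one extra bridge $z$, at a given place and of random type. A trail through $z$ with at most $t$ steps is specified by a list of instructions: the number of steps, the position of $z$, the direction taken from it, and the places and turns of the corners. For large $t$ there are at most $t^5$ lists. Exploring the trail finds at most $t$ bridges, so for each list
\begin{equation}\label{e.length}
\P^z(\text{the trail is longer than }4St)\le\P(\mathrm{Poisson}(2t)\le t)\le e^{-t/4}.
\end{equation}

\begin{defn}[Ghosts, patterns and density]
The \emph{ghost} bridges form an independent copy $\omega^g$ of $\omega$. A \emph{pattern} $W$ consists of a finite set $b(W)$ of bridges, each declared real or ghost, and finitely many non-overlapping closed vertical intervals. Each interval has an end at a foot of $b(W)$, and each bridge has a foot at the end of an interval. The pattern \emph{occurs} if its real bridges lie in $\omega$, its ghost bridges lie in $\omega^g$, and no foot of $\omega$ is interior to an interval. It occurs \emph{within} a set if, in addition, its intervals lie in that set.

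The \emph{density} $\dens\cW$ of a family of patterns is the least $\theta$ with the following property. For every set $Z$ of places for bridges, the expected number of pairs $(W,z)$, with $W\in\cW$ occurring and $z\in b(W)$ placed in $Z$, is at most $\theta\nu(Z)$.

A \emph{$g$-circuit} is a circuit of $\omega\cup\zeta$, for some $\zeta\subset\omega^g$, which crosses each bridge of $\zeta$ exactly once and has at most two passages that are corners or ghosts.
\end{defn}

All our families are invariant under rotation of the poles. Write $R(W)$ for the set of bridges touching an interval of $W$. By the Mecke formula, occurring patterns have intensity
\begin{equation}\label{e.intensity}
\Lambda(dW)=e^{-\nu(R(W))}\prod_{z\in b(W)}\nu(dz).
\end{equation}
The density of a family without ghosts is the supremum over $z$ of the $\P^z$-expected number of members containing $z$. Declaring a bridge to be a ghost does not alter \eqref{e.intensity}. So passing from a family of circuits with at most $k$ steps to the corresponding $g$-circuits multiplies the density by at most $2k^2$.

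The next lemma replaces a union bound over space. Its proof uses the resampling idea of Moser and Tardos \cite{MT10}.

\begin{lemma}\label{l.resample}
Fix $r\ge1$, let $t$ be large, and let $1\le\ell\le t^2$. Let $\cW$ be a family of density at most $\theta$ whose members have at most $\ell$ bridges. Under $\P^z$, consider the trails through $z$ with at most $t$ steps.
\begin{enumerate}
\item With probability at least $1-t^{13}\theta-e^{-t/5}$, no member of $\cW$ occurs within any of them. This remains true if the occurrence of $W$ also requires an event determined by $W$ and $\omega^g$.
\item Suppose that each member has length at most $\ell$. With probability at least $1-(t^{13}\theta)^r-e^{-t/5}$, one can discard at most $16r\ell$ segments from each trail so that no member occurs within the rest.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (2). Fix a list of instructions and let $\Gamma$ be its trail. By \eqref{e.length} we may suppose that $\Gamma$ has length at most $4St$. Discard the segments touched by $z$, and put $\omega_0=\omega$. In round $i$, choose if possible a member $W_i$ that occurs within the remaining segments. Delete its ghost bridges, and replace $\omega_{i-1}\cap R(W_i)$ by a fresh Poisson sample to obtain $\omega_i$. Then discard each segment of $\Gamma$ touched by a deleted or inserted bridge. Nothing has changed on the segments that remain.

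With conditional probability at least $\frac12$, at most $2r\ell$ bridges are inserted in the first $r$ rounds, and then at most $16r\ell$ segments are discarded. So the probability of failure for $\Gamma$ is at most $2\P(F)$, where $F$ is the event that $r$ rounds are completed with at most $2r\ell$ insertions. Given that $W$ occurs, the operation in a round restores the unconditioned law of $(\omega,\omega^g)$. Summing over the possible choices in each round, we find that the law of $(W_1,\dots,W_r,\omega_r)$, restricted to $F$, is at most $(\Lambda|_{\cW})^{\otimes r}\otimes\P$.

We now locate the $W_i$ in terms of $\omega_r$. Let $Z_0=\{z\}$ and $Z_i=b(W_i)\cup(\omega_r\cap R(W_i))$. On $F$ these sets have at most $1+3r\ell$ elements in all, and they cover the difference between $\omega_0$ and $\omega_r$. For a bridge $y$, let $U(y)$ be the set of points that can be reached in $\omega_r$ from a foot of $y$ with at most $t$ steps, two corners and length $4St$. We include both feet of any bridge reached. The vertical $\ell$-neighbourhood of $U(y)$ has length at most $Ct^3\ell$.

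Order the indices by the distance from $z$, along $\Gamma$, at which a foot of $Z_i$ is first met. Between consecutive feet of $\bigcup Z_i$, the trail $\Gamma$ is also a path in $\omega_r$. Hence some bridge of $Z_i$ has a foot in $U(y)$, for a bridge $y$ in an earlier set. It follows that $b(W_i)$ has a foot within vertical distance $\ell$ of $U(y)$. Given $\omega_r$ and the earlier patterns, this confines $W_i$ to a set of $\Lambda$-measure at most $Ct^7\theta$. Integrating in reverse order gives $\P(F)\le r!\,(Ct^7\theta)^r$. A sum over lists proves (2).

For (1), members containing $z$ contribute at most $\theta$. Any other member within $\Gamma$ has length at most $4St\le t^2$. We run one round with $\ell=t^2$ and nothing discarded. The location argument uses only $W_1$ and $\omega_1$, so an extra condition on $\omega^g$ merely thins $\Lambda$.
\end{proof}

Apply part (1) to patterns made of one bridge and one interval of length $n$. If $n\le t\le n^{100}$ and $n$ is large, we see that with $\P^z$-probability at least $1-e^{-\sqrt n}$,
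\begin{equation}\label{e.short}
\text{each segment of these trails has length at most $n$ and at most $2n$ ghost feet.}
\end{equation}

Fix $c_0\in(0,1)$ and a large integer $n_0$. Set $\delta=c_0^2/100$, $n_j=n_0^{3^j}$ and $D=1100$. A \emph{fresh path} is a meander in an independent copy of $\omega$, stopped if it returns to its starting point.

\begin{defn}[Open arcs]
Let $\gamma$ be an arc with at least $2n_i$ steps. Start a fresh path at the point, and in the direction, in which the meander leaves the last bridge of $\gamma$. Let $a_i(\gamma)$ be the probability that within $2n_i$ steps, at a positive time before it is stopped, this path meets the trace of the last $2n_i$ steps of $\gamma$. An arc with $2n_j$ steps is \emph{$j$-open} if $a_0\le\delta$ and $a_{i+1}-a_i\le1/n_i$ for all $i<j$. In that case $a_j\le2\delta$.

Let $\cB_j$ be the family of arcs with $n_j^3$ steps that have no $j$-open sub-arc. Let $\cC_j$ be the family of circuits with between $n_j$ and $n_{j+1}$ steps.
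\end{defn}

\begin{prop}\label{p.criterion}
Suppose that the following hold for some $n_0\ge n_*(S,c_0)$.
\begin{enumerate}
\item[(a)] The loop through any given point has at least $n_0$ segments with probability at least $c_0$.
\item[(b)] Take a passage of the meander across a given bridge of random type. Run independent fresh paths backwards from the entry foot and forwards from the exit foot, for $2n_0$ steps each. Their traces meet with probability at most $\delta$.
\item[(c)] $\dens\cC_i\le n_i^{-D}$ for $i=0,1,2$.
\item[(d)] $\dens\cB_0\le n_0^{-D}$.
\end{enumerate}
Then the loop through any given point is infinite with probability at least $c_0/2$.
\end{prop}

In the next five lemmas we assume (a), (b) and the induction hypothesis
\begin{equation}\label{e.ind}
\dens\cC_i\le n_i^{-D}\quad(i\le j+2),\qquad\dens\cB_j\le n_j^{-D},
\end{equation}
and we write $n=n_j$. Consider the first foot above a given point. This shows that
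\begin{equation}\label{e.close}
\P(\text{the loop through the point belongs to }\cC_i)\le e^{-n_i/S}+n_i\dens\cC_i.
\end{equation}

\begin{lemma}\label{l.increment}
For $i\le j$ we have $\E^z\sum_\gamma(a_{i+1}(\gamma)-a_i(\gamma))\le n_i^{-1000}$, where the sum is over arcs through $z$ with $2n_{i+1}$ steps.
\end{lemma}

\begin{proof}
Given $\gamma$, run the fresh path in the configuration equal to $\omega$ off $R(\gamma)$ and to $\omega^g$ on $R(\gamma)$. It follows the true continuation of $\gamma$ until it first meets the trace of $\gamma$. It does so by reaching either a bridge of $\gamma$ or a ghost bridge touching $\gamma$, and in both cases a $g$-circuit is closed. On the event counted by $a_{i+1}-a_i$, this $g$-circuit has at least $n_i$ steps. It lies within an arc through $z$ with at most $t=4n_i^3$ steps. By Lemma \ref{l.resample} (1), the expectation is at most $t^5(t^{13}\cdot4t^2n_i^{-D}+e^{-t/5})$.
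\end{proof}

\begin{lemma}\label{l.open}
We have $\dens\cB_{j+1}\le n_{j+1}^{-D}$.
\end{lemma}

\begin{proof}
Call an arc with $2n^3$ steps irregular if $a_{j+1}-a_j>1/n$. By Lemma \ref{l.increment}, irregular arcs have density at most $n^{-999}$. Let $\cW$ consist of the irregular arcs and members of $\cB_j$ that have length at most $\ell=2n^4$. Apply Lemma \ref{l.resample} (2) with $t=n^9$ and $r=10$, together with \eqref{e.short}. Outside an event of probability $n^{-7000}$, each arc through $z$ with $t$ steps has $3n^3$ consecutive steps containing no irregular arc and no member of $\cB_j$. A $j$-open arc ends among the last $n^3$ of these steps, and the arc with $2n^3$ steps ending at the same place is $(j+1)$-open. So the density is at most $t^5n^{-7000}$.
\end{proof}

We now introduce the chain with finite memory. Its states are arcs with $n$ steps, with the measure $\mu=\Lambda/(2\beta)$. Given that $\gamma$ occurs, let $P(\gamma,\cdot)$ be the law of the next $n$ steps, killed if a segment is repeated. On the possible continuations $\gamma'$,
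\begin{equation}\label{e.kernel}
P(\gamma,d\gamma')=e^{-\nu(R(\gamma')\setminus R(\gamma))}\prod_{z\in b(\gamma')\setminus b(\gamma)}\nu(dz).
\end{equation}
An arc has at most one predecessor, so $\mu P\le\mu$. All functions of a state will be invariant under rotation and reflection of the poles. Let $\cG$ be the set of states $\gamma$ such that a fresh path leaving $\gamma$ meets the trace of $\gamma$ within $2n$ steps with probability at most $2\delta$. The last $n$ steps of a $j$-open arc form such a state.

\begin{lemma}\label{l.nash}
Let $f\ge0$ be bounded and $\mu$-integrable, and let $f_{\cG}=f\one_{\cG}$. Then
\[
\langle f,(1-P)f\rangle\ge c\,\|f_{\cG}\|_2^2\,\min\bigl\{1,(\|f_{\cG}\|_2/\|f_{\cG}\|_1)^{4/d_0}\bigr\}.
\]
\end{lemma}

\begin{proof}
Write $\mathcal D$ for the left side. Since $P$ is sub-Markov and $\mu P\le\mu$,
\begin{equation}\label{e.ksteps}
\iint(f(\gamma)-f(\gamma'))^2\,\mu(d\gamma)P^k(\gamma,d\gamma')\le2k^2\mathcal D.
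\end{equation}
Call a fresh path \emph{long} if it completes $2n$ steps. By (a) and \eqref{e.close}, this has probability at least $c_0/2$.

Extend the two paths in (b) to $2n$ steps, and let $z$ be the bridge. We claim that, with probability at most $2\delta$, both are long and their traces meet. Meetings within $2n_0$ steps of each contribute at most $\delta$. If the backward path passes through the exit foot at a later step, then $z$ lies on a member of some $\cC_i$ with $i\le j$. If it never does so, it is an arc $\gamma$ of $\omega\cup\{z\}$, and the remaining meetings have conditional probability at most $a_j(\gamma)-a_0(\gamma)$. The claim follows from \eqref{e.ind} and Lemma \ref{l.increment}.

Consider a fresh path from the pole $v$, conditioned to be long, and the state formed by its steps $n+1,\dots,2n$. Let $\psi(v)$ be a median of $f$ at this state, and $\phi(v)$ a median of $f$ at its reversal. For four consecutive states of the chain started from $\mu$, record the directed edge $(v,w)$ of the bridge between the second and third. By \eqref{e.intensity} and \eqref{e.kernel}, their joint measure, modulo rotation and reflection, is at least $\Delta^{-1}$ times the law of the two paths above, restricted to long pairs with disjoint traces. Each prescribed combination of sides of the two medians retains probability at least $c_0^2/16-2\delta$. Hence $\phi,\psi\in\ell^2(V)$, and \eqref{e.ksteps} with $k=3$ gives
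\[
\Delta^{-1}\sum_{(v,w):\,v\sim w}(\phi(v)-\psi(w))^2\le C\mathcal D.
\]
It follows that $\cE_G(\phi+\psi)\le C\mathcal D$. By \eqref{e.sob}, $\|\psi\|_q^2\le C\mathcal D$ with $q=2d_0/(d_0-2)$.

Let $\Psi(\gamma)=\psi(w)$, where $w$ is the pole onto which $\gamma$ exits. The states exiting onto a given pole have measure at most one, so $\|\Psi\|_q^2\le C\mathcal D$. From $\gamma\in\cG$, the law of the next two states is at least that of a fresh path, restricted to be long and to avoid $\gamma$. Each side of the median retains probability at least $c_0/4-2\delta$. So \eqref{e.ksteps} with $k=2$ gives $\|(f-\Psi)\one_{\cG}\|_2^2\le C\mathcal D$. By H\"older's inequality,
\[
\|f_{\cG}\|_2^2=\langle f_{\cG},f-\Psi\rangle+\langle f_{\cG},\Psi\rangle\le C\sqrt{\mathcal D}\,\bigl(\|f_{\cG}\|_2+\|f_{\cG}\|_1^{2/d_0}\|f_{\cG}\|_2^{1-2/d_0}\bigr).\qedhere
\]
\end{proof}

\begin{defn}[Free stretch]
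A \emph{chord} of a $g$-circuit is a real or ghost bridge that touches two of its segments at cyclic distance greater than $n$. A \emph{free stretch} is a sub-arc with $4n^5$ steps that is touched by no chord and contains no member of $\cB_j$.
\end{defn}

\begin{lemma}\label{l.free}
Let $t=2n^{81}$. The $g$-circuits with at most $t$ steps that have a free stretch have density at most $t^{16}n^{-d_0/4}$.
\end{lemma}

\begin{proof}
At the cost of a factor $2t^2$ we consider circuits, and we work under $\P^z$. A free stretch has $n^5+3n$ consecutive steps not touched by $z$. Omitting the first $2n$ and the last $n$, we find $n^2$ places where a $j$-open arc ends, and $n$ of these are congruent modulo $n$. So these steps contain consecutive states $\gamma_{-1},\gamma_0,\dots,\gamma_{k+1}$ such that at least $n$ of $\gamma_0,\dots,\gamma_k$, including $\gamma_0$, lie in $\cG$. The rest of the circuit is a trail $X$ through $z$ with more than $n$ steps. No real or ghost bridge joins $X$ to $\gamma_i$ for $0\le i\le k$, or joins two non-consecutive states. Fix the list of instructions for $X$, condition on $X$, and reveal the states in order.

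\emph{The first states.} By \eqref{e.length} we may suppose that $\gamma_{-1}$ has length at most $4St$. Consider arcs $\gamma$ that share no bridge with $X$. Conditioning on $X$ multiplies their intensity by at most $e^{\nu(R(\gamma)\cap R(X))}$, and requiring that no ghost joins them to $X$ cancels this factor. So the restricted law $\pi$ of $\gamma_0$ is at most $\Lambda$, and its initial height lies in an interval of length $8St$. Since $\pi$ has mass at most one, invariance under rotation gives $\int f\,d\pi\le(16St)^{1/2}\|f\|_2$.

\emph{The middle states.} Let $X_i$ be everything revealed up to and including $\gamma_i$. For $0\le i<k$, the state $\gamma_{i+1}$ uses no bridge of $X_i$ outside $b(\gamma_i)$. Its conditional law therefore exceeds \eqref{e.kernel} by at most the factor $e^{\nu(Z_i)}$, where $Z_i=(R(\gamma_{i+1})\cap R(X_i))\setminus R(\gamma_i)$. We also require that $Z_i$ contains no ghost. A bridge has only two feet, so these regions are disjoint up to null sets, and the factors cancel again. Thus $\gamma_0,\dots,\gamma_k$ are dominated by the chain $P$ started from $\pi$.

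\emph{The last state.} Let $A$ be the set of at most $2t+2$ poles touched by bridges of $X$. Given that $\gamma$ occurs, let $H_0(\gamma)$ be the probability that one of the next $n+1$ steps lies on a pole in $A$. Tracing back from the segments on those poles gives $\|H_0\|_1\le(n+1)|A|$. Now replace $\omega$ by $\omega^g$ on $R(X_k)\setminus R(\gamma_k)$. Before $\gamma_{k+1}$ can be affected by this change, it reaches a real or ghost bridge touching $X$. So the continuation in the modified configuration visits $A$ within $n+1$ steps. This has probability at most $H_0(\gamma_k)$, and the path up to that time does not involve the ghost regions used before.

Kill the chain with probability $1/t$ at each step, which costs at most a factor $4$, and call the new kernel $P_*$. Let $\tilde P$ be the kernel that it induces on $\cG$, and let $H=\one_{\cG}\sum_kP_*^kH_0$. Then $\|H\|_1,\|H\|_2\le t^3$. For every $i<n$, the probability that we are bounding is at most $4\int\tilde P^iH\,d\pi$. Averaging over $i$ with Poisson weights bounds it by $8\int f_{n/2}\,d\pi$, where $f_y=e^{y(\tilde P-1)}H$.

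Let $\bar f_y$ be the expected value of $f_y$ at the first visit of the killed chain to $\cG$. It is bounded and integrable, and $(1-P_*)\bar f_y=\one_{\cG}(1-\tilde P)f_y$. Hence $\|f_y\|_1$ is non-increasing and $\langle f_y,(1-\tilde P)f_y\rangle\ge\langle\bar f_y,(1-P)\bar f_y\rangle$. By Lemma \ref{l.nash}, the function $F(y)=t^{-6}\|f_y\|_2^2\le1$ satisfies $F'\le-cF^{1+2/d_0}$. So $\|f_{n/2}\|_2\le Ct^3n^{-d_0/4}$. It remains to multiply by $C\sqrt t$, by the $t^5$ lists, by the maximal number $t^5$ of circuits, and by $2t^2$.
\end{proof}

\begin{lemma}\label{l.circuits}
We have $\dens\cC_{j+3}\le n_{j+3}^{-D}$.
\end{lemma}

\begin{proof}
Let $t=2n^{81}$. Let $\cW$ consist of the $g$-circuits with between $n$ and $n^6$ steps and the members of $\cB_j$, in both cases of length at most $\ell=n^7$. Its density is at most $3n^{6-D}$. Apply Lemma \ref{l.resample} (2) to $\cW$ with $r=1000$, apply Lemma \ref{l.resample} (1) to the family in Lemma \ref{l.free}, and assume \eqref{e.short}. The exceptional probability is at most $n^{-39000}$. As $t^5n^{-39000}\le n^{-27D}$, it suffices to show that otherwise no circuit $O\in\cC_{j+3}$ passes through $z$.

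Suppose that one does. No $g$-circuit within $O$ has a free stretch. Discard $M\le Cn^7$ segments, including those at the corners, so that no member of $\cW$ occurs within the rest. The rest is a union of at most $M$ arcs.

We claim that no $g$-circuit with at least $n$ steps lies within the rest. If one does, take one with the fewest steps. It has more than $n^6$ steps. A chord would divide it into two shorter closed paths, each with at least $n$ steps. One of these would inherit at most one corner or ghost passage, and so would be a $g$-circuit. Hence there is no chord, and the minimal $g$-circuit has a free stretch. This contradiction proves the claim.

By the claim, no bridge touches two segments that are more than $n$ apart on one remaining arc. Two bridges joining the same pair of remaining arcs close a $g$-circuit, so all such bridges touch each of the two arcs within $n+2$ consecutive segments. By \eqref{e.short}, at most $M(2n+2)$ bridges touch discarded segments. Altogether at most $n^{16}$ segments of $O$ are discarded or touched by a chord. Since $O$ has at least $n^{27}$ steps, it has a free stretch, a contradiction.
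\end{proof}

\begin{proof}[Proof of Proposition \ref{p.criterion}]
By (c), (d) and Lemmas \ref{l.open} and \ref{l.circuits}, the bounds \eqref{e.ind} hold for every $j$. Subtract the sum of \eqref{e.close} over $i$ from the probability in (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.three} (1)]
Take $c_0=\frac12$, fix $n_0$ large, and let $u\to1$ and $\beta\to\infty$. Consider the trails and fresh paths with at most $2n_3$ steps at a given place. With probability $1-o(1)$, uniformly in the place, they use only crosses and are shorter than $\beta/10$. Such arcs are monotone in height. This gives (a), (b) and (d).

A circuit of this kind consists of two stirring trajectories between a bottom bridge and a top bridge. Suppose that it passes through $z$ and has $k$ steps, so that it has at least $k/2$ bridges. The expected number of such circuits of height less than $k/100$ is at most $Ck^5e^{-ck}$. Otherwise one end, say the top, is at least $k/200$ from the height of $z$. The configuration at and below that height leaves at most $Ck^5$ choices for the two poles occupied there. By Lemma \ref{l.two}, for each choice the expected number of top bridges is at most $C\int_{k/200}^\infty y^{-d_0/2}dy$. Summing over $k$ gives (c).
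\end{proof}

\begin{proof}[Proof of Proposition \ref{p.three} (2)]
Let $2c_0$ be the survival probability of a Poisson$(1+\varepsilon)$ branching process. Fix $n_0$ large in terms of $S$ and $\varepsilon$, and let $\Delta\to\infty$. All errors below are uniform in $G$, $u$ and $\beta\ge1+\varepsilon$. In an exploration with boundedly many steps, each new bridge leads to a uniform vertex among $\Delta-O(1)$ neighbours. So with probability $1-o(1)$ it always leads to a new pole, and the bridges found form a tree. For the same reason, two independent paths from different poles use disjoint sets of poles with probability $1-o(1)$. This gives (b).

An arc crosses each bridge at most twice. So if it has $n_0^3$ steps and its bridges form a tree, then some step after the first $2n_0$ exits onto a new pole. There $a_0=o(1)$, which gives (d).

Consider a circuit whose $b$ bridges form a tree. Each bridge at which there is no corner is crossed twice. Hence the circuit completely covers all but at most four of its $b+1$ poles. For large $b$, its exploration therefore reveals a region of $\nu$-measure at least $(1+\varepsilon/2)b$ while finding at most $b$ bridges. For each list of instructions this has probability at most $e^{-c(\varepsilon)b}$. The circuit has at most $2b$ steps, so (c) follows.

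Finally, a loop whose bridges form a tree covers all its poles, and these poles form a whole cluster of edges carrying bridges. The cluster of a given vertex has at most $n_0$ vertices with probability at most $1-2c_0+o(1)$. This gives (a).
\end{proof}

\section{Transience under polynomial growth}\label{s.poly}

\subsection{Outline of Proof}

We prove Proposition \ref{p.three} (3). The bridges are added in stages of decreasing intensity; Schramm \cite{Sch05} grew long cycles in stages on the complete graph. At scale $m$, we cut the long loops into \emph{blocks} of length about $m$. Two blocks are joined by a conductance equal to the intensity of possible bridges between them. The induction hypothesis says that each conductance is small and that the network satisfies a Hardy inequality of dimension greater than two.

After the next bridges are added, a loop moves through the old blocks much like a Markov chain, for $s$ steps, where $s$ is a small power of $m$. A function that is constant on new blocks is thus nearly invariant under about $s$ steps of this chain. This gains a factor close to $s$ in the Hardy inequality, whereas the increase in volume costs only $s^{3/4}$. Matrix concentration makes the comparison hold for all functions at once, as it does in the sparsification of Laplacians \cite{KS16}. The outcome is Proposition \ref{p.step}.

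The hypothesis fails at rare places. We resample these places, advance several scales, and then restore them, by which time they are too small to matter. A local connectivity property allows the Hardy inequalities in different balls to be glued.

\subsection{Blocks and contacts}

Here $u=1$, $G$ is transitive with $|B(r)|\asymp r^d$ for some $d\ge3$, and $\beta$ is large. The notation of Section \ref{s.high} is not used. By \cite[Sections 5 and 14]{Woe00},
\begin{equation}\label{e.fk}
\|g\|_2^2\le C\,|\supp g|^{2/3}\,\cE_G(g),\qquad\sup p_y\le Cy^{-3/2}.
\end{equation}
Write $B_x=B(o,x)$, and let $\partial A$ be the inner vertex boundary of $A\subset V$. Then
\begin{equation}\label{e.iso}
\min\{|B_x\cap A|,|B_x\setminus A|\}\le Cx\,|B_{3x}\cap\partial A|.
\end{equation}
Indeed, join each pair of vertices at distance at most $2x$ by a uniform geodesic. The graph is amenable, hence unimodular, so each vertex is used on average at most $(2x+1)|B_{2x}|$ times. Every geodesic from $B_x\cap A$ to $B_x\setminus A$ meets $B_{3x}\cap\partial A$.

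Put $\kappa=10^{-5}$. To a scale $m$ we attach the parameters
\[
s=m^\kappa,\quad h=s^{1/100},\quad\lambda=h^{\kappa/100},\quad\eta=s^{-500},\quad N=s^{1000},\quad L=h^4m,
\]
and the function $\Theta(k)=h(1+(k/N)^{3/4})$. The next scale is $m'=ms$, and its parameters carry primes. In particular $h'=h\lambda^{100}$, $N'=Nh$ and $\eta'=\eta h^{-1/2}$. The scales that we use are $m_0=\sqrt\beta$ and $m_{k+1}=m_k'$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(m^{-K})$ for every $K$. We work in balls of radius at most a fixed power of $m$. Every loop has length at least $\beta$, and $\beta\le m^2$, so all union bounds below have polynomially many terms.

A \emph{strand} is a connected part of a loop. The \emph{contact} $c(A,A')$ between disjoint sets is the $\nu$-measure of the bridges that touch both. A set \emph{meets} a ball if it meets a pole above that ball.

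\begin{defn}[Blocks and cells]
At scale $m$, a loop is \emph{short} if its length is at most $m$, \emph{long} if its length is at least $L$, and \emph{medium} otherwise. Place independent Poisson \emph{marks} on the poles at rate $1/m$. A \emph{divider} is a mark on a long loop with no other mark within distance $m$ along the loop. The dividers cut the long loops into \emph{blocks}, and $i^+$ is the block following $i$. A \emph{cell} is a block, a medium loop or a short loop. For a function $f$ on blocks, let
\[
\cE(f)=\frac1m\sum_{\{i,j\}}c(i,j)(f_i-f_j)^2.
\]
\end{defn}

\begin{defn}[Healthy configuration]
A configuration with marks is \emph{healthy} at scale $m$ in $B(o,R)$ if each strand of length one meeting $B(o,R+m^4)$ crosses at most $m$ bridges, and the following hold for strands and blocks that meet $B(o,R)$.
\begin{enumerate}
\item[(H1)] Each strand of length $\lambda m$ on a long loop contains a divider.
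\item[(H2)] Any two disjoint strands of length at most $m$ have contact at most $\eta m$.
\item[(H3)] Each strand of length at most $m$ has total contact at most $s^{-10}m$ with the medium loops other than its own.
\item[(H4)] For each $f$ supported on these blocks and each set $A$ of blocks, $\|f\one_A\|^2\le\Theta(|A|)\cE(f)$.
\end{enumerate}
It is \emph{very healthy} if (H4) holds with $\Theta/\log m$ in place of $\Theta$. Norms are those of $\ell^2$.
\end{defn}

\begin{lemma}\label{l.hardy}
Suppose that $\|f\|^2\le K\Theta(|\supp f|)\cE(f)$ for all $f$ supported on a given finite set of blocks. Then $\|f\one_A\|^2\le CK\Theta(|A|)\cE(f)$ for all such $f$ and all $A$.
\end{lemma}

\begin{proof}
We may take $f\ge0$. Let $k=|A|$ and let $y_j$ be the $(2^jk)$-th largest value of $f$. The hypothesis for $(f-y_{j+1})_+$ gives $2^jk(y_j-y_{j+1})^2\le2^{3(j+1)/4}K\Theta(k)\cE(f)$. Summing over $j$ yields $ky_0^2\le CK\Theta(k)\cE(f)$. Finally, apply the hypothesis to $(f-y_0)_+$.
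\end{proof}

\subsection{From one scale to the next}

Blocks at scales $m$ and $m'$ are called old and new. An old block \emph{survives} in a configuration $\omega'$ if it is a strand of $\omega'$ contained in a new block.

\begin{prop}\label{p.step}
Fix $K$. Let $\omega$ be healthy at scale $m$ in $B(o,R)$, where $m^6\le R\le m^K$, and put $B'=B(o,R-m^5)$. Let $\xi$ be a Poisson process of intensity $\epsilon\nu$, with $\frac12\le\epsilon hm\le1$, and sample marks at scale $m'$. W.o.p., the following hold for every $\omega'$ that differs from $\omega\cup\xi$ in at most $\sqrt\lambda$ bridges.
\begin{enumerate}
\item The configuration $\omega'$ is very healthy at scale $m'$ in $B'$.
\item Each new block meeting $B'$ contains a survivor, and each old block meeting $B'$ has positive contact with a survivor.
\item For each $f'$ supported on new blocks meeting $B'$, there is an $f$ supported on old blocks meeting $B(o,R)$ which agrees with $f'$ on survivors and satisfies $\cE(f)\le2s\,\cE'(f')$.
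\end{enumerate}
Moreover, each old block meeting $B'$ survives in $\omega\cup\xi$ with probability at least $1-4\lambda/h$.
\end{prop}

The proof occupies this subsection. Cells and dividers are old unless we say otherwise. Every cell considered lies within distance $m^4/2$ of $B(o,R-m^4)$. Let $\mathcal H$ be the space of functions supported on the blocks that meet this last ball.

By (H2), disjoint strands of length at most $L$, and in particular distinct cells, have contact at most $\bar c=4h^8\eta m$. Let $d_i=\sum_{j\ne i}c(i,j)$, the sum being over blocks. From (H1) and (H4) we obtain
\begin{equation}\label{e.weights}
\frac m{2h}\le d_i\le\lambda m,\qquad\sum_j\rho_jf_j^2\le3hb\,\cE(f)\quad\text{whenever }0\le\rho\le b\text{ and }\sum\rho\le bN.
\end{equation}

The bridges of $\xi$ link the cells into \emph{clusters}. A block is \emph{untouched} if no bridge of $\xi$ touches it. Two blocks are \emph{close} if they are at most $s^2$ blocks apart on one loop. A cluster is \emph{small} if it has at most $h^4$ bridges and length at most $h^5m$. It is \emph{simple} if it is small and contains no two close blocks.

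Follow $\omega\cup\xi$ from the initial divider of a block $i$. The path stays in the cluster of $i$ until it reaches the final divider of some block $j$ in that cluster. We call this a \emph{step}, and set $U(i)=j^+$. The map $U$ is a bijection from the blocks of a finite cluster to their successors. Let $\tilde U(i)=U(i)$ if the cluster of $i$ is simple, and $\tilde U(i)=i^+$ otherwise. The \emph{free chain} $(i_t)$ applies $\tilde U$ with an independent copy of $\xi$ at each step. Its kernel $Q$ is doubly stochastic. A collection of steps, of $U$ or of the free chain, is \emph{clean} if their clusters are simple and pairwise disjoint.

\begin{lemma}\label{l.explore}
\begin{enumerate}
\item W.o.p.\ every cluster is small.
\item W.o.p., take any two trajectories of $U$ with at most $s^{3/2}$ steps each, which together enter no block twice. All but $\lambda$ of their steps have a simple cluster different from those of all earlier steps.
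\item Run the free chain from counting measure. Given $i_t$ and $i_{t+1}$, the steps within $s^{3/2}$ of $t$ are clean with probability at least $1-s^{-100}$.
\item On clean collections of at most $2s^{3/2}$ steps, forming one or two trajectories, the law of the clusters under $U$ has density between $1$ and $2$ with respect to their law under independent free chains.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Explore a cluster one cell at a time, for at most $h^4+1$ cells. By (H3), the total intensity of bridges leading to another medium loop is at most $s^{-9}$. So w.o.p.\ at most $\lambda$ of these cells are medium. Their total length is then at most $3\lambda h^4m$, and the number of bridges found is dominated by a Poisson$(3\lambda h^3)$ variable. W.o.p.\ this is less than $h^4$, so the exploration has ended.

(2) Reveal the clusters of successive steps, one bridge at a time. A cell is \emph{seen} once it has been entered or touched by a revealed bridge. By (1), at most $s^2$ cells are seen. A \emph{coincidence} is a bridge leading from the cell being explored to another cell that is seen, or close to a seen block. The total intensity of coincidences is at most $3\epsilon\bar cs^6\le s^{-400}$, so w.o.p.\ there are at most $\log m$ of them. Each cluster that is not simple contains one.

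Say that a step from $i$ \emph{stays} if it leads to $i^+$. If $i$ had not been seen, the step fails to stay with conditional probability at least $c\epsilon d_i\ge ch^{-2}$. So w.o.p.\ no $h^3$ consecutive steps from previously unseen blocks all stay.

Call a block a \emph{seed} if it starts a trajectory or is first seen through a bridge. The seen blocks form runs along the old loops, each consisting of a seed and at most $2s^{3/2}$ following blocks that are not seeds. Except at the start of the second trajectory, a cluster is repeated only when a seed is entered from the end of a run. Either this run covers its loop, or the entered seed and the seed of the run are distinct and close. In the latter case, one of them starts a trajectory or was found by a coincidence. Each seed is involved at most twice. So, until some run covers its loop, there are at most $2\log m+5$ repetitions. A long loop has at least $h^4/\lambda$ blocks, and each block of a run after the first two is entered by a staying step or at a repetition. The first covering run would thus contain $h^3$ consecutive staying steps from unseen blocks. Hence there is no such run.

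(3) The reversed free chain applies $\tilde U^{-1}$ with independent copies of $\xi$. Explore forwards and backwards as in (2). With probability at least $1-s^{-300}$, all clusters are small, there is no coincidence, and no $h^3$ consecutive steps stay. Then different runs never meet and no run covers its loop, so the steps are clean. If $i_{t+1}=i_t^+$, we have conditioned on an event of probability at least $\frac12$. Otherwise the cluster of step $t$ is simple. We may then condition on it and take its blocks as seeds.

(4) The two laws differ only in that the free chains require twice over that no bridge joins two of the clusters. The density is $e^{\epsilon c_*}$, where $c_*\le s^4\bar c$ is the total contact between different clusters.
\end{proof}

\begin{lemma}\label{l.composition}
W.o.p.\ the following holds in $\omega\cup\xi$ for every $x\in[m'/h,s^2m]$. A strand of length at most $x$ passes at most $2x/m$ dividers. At least half of a strand of length $x$ consists of untouched blocks. A strand of length one crosses at most $\lambda$ bridges of $\xi$.
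\end{lemma}

\begin{proof}
It is enough to consider integer lengths and starting heights. Along the strand, bridges of $\xi$ are discovered at rate at most $\epsilon$, and each is crossed at most twice. This gives the last assertion. It also shows that w.o.p.\ the strand consists of at most $5x/(hm)$ strands of $\omega$, which gives the first. By (H3), w.o.p.\ it visits at most $\lambda$ medium loops, and their total length is at most $\lambda L\le x/4$. Each piece outside these loops consists of untouched blocks, apart from a length of at most $2\lambda m$.
\end{proof}

Write $\cE_k(f)=\langle f,(1-Q^k)f\rangle=\frac12\sum_{i,j}Q^k(i,j)(f_i-f_j)^2$. We have $Q(i,i^+)\ge\frac12$, and $Q(i,j^+)\ge\epsilon c(i,j)/2$ when $i$ and $j$ are not close. Close pairs contribute at most $2s^6(\bar c/m)\sum(f_i-f_{i^+})^2$ to $\cE(f)$. Therefore
\begin{equation}\label{e.elliptic}
\cE(f)\le Ch\,\cE_1(f).
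\end{equation}

\begin{lemma}\label{l.contacts}
W.o.p., any two disjoint strands of $\omega\cup\xi$ of length at most $m'$ have contact at most $h^{25}\eta m$.
\end{lemma}

\begin{proof}
Let $\rho$ be a function on blocks with $0\le\rho\le b$ and $\sum\rho\le bN$. Let $\psi$ be its potential for the free chain killed on leaving our region, so that $(1-Q)\psi=\rho$ there. We use Stampacchia's truncation. For $\phi=(\psi-y)_+$ we have $\cE_1(\phi)\le\langle\phi,\rho\rangle=:I(y)$. By \eqref{e.weights} and \eqref{e.elliptic}, $\langle\phi^2,\rho\rangle\le b_1I(y)$, where $b_1=Ch^2b$. Hence $I(0)\le bb_1N$ and $I(y+b_1)\le I(y)/4$. Also $\max\phi^2\le Ch^2I(y)$. After $\log N$ iterations we get $\max\psi\le h^3b$.

Now let $\rho$ be a function on cells with the same bounds. Reward each step of the free chain that has a simple cluster with the sum of $\rho$ over that cluster. Each reward is at most $2h^4b$, and the mean rewards from the different blocks sum to at most $2h^4bN$. So the expected total from any block is at most $2h^7b$. By the Markov property the total has an exponential tail on this scale, and w.o.p.\ it is at most $h^8b$.

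Take two independent free chains with at most $2s$ steps. First let $\rho$ be the contact with a fixed cell. This shows that every cell has total contact at most $h^8\bar c$ with the other cells in the simple clusters of the first chain. Next use this total contact as $\rho$ for the second chain; its sum is at most $2sh^5m$. When the steps of both chains form a clean collection, the contact between the two families of clusters is therefore w.o.p.\ at most $h^{16}\bar c$. By Lemma \ref{l.explore} (4), both bounds hold w.o.p.\ for all clean trajectories of $U$.

By Lemmas \ref{l.explore} (2) and \ref{l.composition}, the two strands are covered by the clusters of at most $\lambda+2$ jointly clean trajectories and at most $\lambda+2$ exceptional clusters. A cell met by both strands lies in an exceptional cluster. Each strand meets it in at most $3h^4$ pieces, so the contact inside that cell is at most $9h^8\bar c$. The total is at most $C\lambda^2h^{16}\bar c$.
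\end{proof}

The \emph{exploration from a cell $x$} reveals the cluster of $x$, and then the clusters of the first $s^{3/2}$ steps of $U$ from each of its blocks, together with the new marks on them. It stops as soon as it finds that a cluster is not small. Let $S_x$ be the set of cells that it sees, and put $q=s^3$. Then $|S_x|\le q$. Since $U$ is injective and w.o.p.\ all clusters are small, we also have $\sum_x\P(y\in S_x)\le q$ for every cell $y$.

\begin{lemma}\label{l.matrix}
Let $\mathcal Q$ be a positive definite quadratic form on a space whose dimension is at most a power of $m$. For each cell $x$, let $Y_x$ be a quadratic form determined by the exploration from $x$, with $0\le Y_x\le\tau\mathcal Q$. Then w.o.p.
\[
\sum_xY_x\ge(1-2s^{-20})\,\E\sum_xY_x-s^{50}\tau\mathcal Q.
\]
\end{lemma}

\begin{proof}
Choose coordinates in which $\mathcal Q=I$. We use the following consequence of the matrix supermartingale in \cite[Section 2]{Tro11}. If $0\le Z_k\le bI$ is a finite adapted sequence with conditional means $\bar Z_k$, then for each real $\theta$ the trace of $\exp(b^{-1}\sum(\theta Z_k-(e^\theta-1)\bar Z_k))$ has mean at most the dimension. Take $\theta=1$ and $\theta=-\delta$, where $\delta=s^{-20}$. This shows that w.o.p.
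\begin{equation}\label{e.chernoff}
(1-\delta)\sum\bar Z_k-\delta^{-1}b\lambda I\le\sum Z_k\le2\sum\bar Z_k+b\lambda I.
\end{equation}

Assign the cells independently and uniformly to $J=\lceil2q^2/\delta\rceil$ groups, and fix a group. Go through the cells in order. For each member $x$ of the group, run the exploration in an independent copy of the bridges and marks, obtaining $S_x^*$ and $Y_x^*$. Copy what it reveals into the true configuration, wherever the latter has not yet been defined. Complete the true configuration with a fresh sample. It then has the correct law. If $S_x^*$ is disjoint from the earlier sets $S_y^*$, then the copies are empty wherever their revealed regions overlap that of $x$, so $Y_x=Y_x^*$. Put $Z_x=Y_x^*$ for members with this property, and $Z_x=0$ for all other cells.

Let $M=\E\sum Y_x$ and $W_y=\sum_x\E[Y_x;\,y\in S_x]$. Then $W_y\le q\tau I$ and $\sum_yW_y\le qM$. Let $W$ be the sum, over members $x$, of $\sum_{y\in S_x^*}W_y$. We have $\sum\bar Z_x\ge(M-W)/J$. The terms of $W$ are independent and at most $q^2\tau I$, and $\E W\le q^2M/J$. So \eqref{e.chernoff} gives $W\le\delta M+q^2\tau\lambda I$. Apply the lower bound in \eqref{e.chernoff} to the $Z_x$, and sum over the groups.
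\end{proof}

\begin{proof}[Proof of Proposition \ref{p.step}]
We work on the events of the preceding lemmas. Each strand of $\omega'$ is a union of at most $3\sqrt\lambda$ strands of $\omega\cup\xi$. So the bound on bridges crossed follows from Lemma \ref{l.composition}, and (H2) follows from Lemma \ref{l.contacts}. A strand of $\omega'$ of length $\lambda'm'$ contains a strand of $\omega\cup\xi$ of length $\lambda^{1/3}m'$. W.o.p.\ every such strand has a new mark at distance more than $m'$ from its ends and from its other new marks. This gives (H1).

\smallskip\noindent\emph{Medium loops.} Call a cell \emph{safe} if its cluster is small and the first $s^{3/2}$ steps from each block of that cluster are clean. By Lemma \ref{l.explore}, a cell is unsafe with probability at most $s^{-99}$. A loop of $\omega\cup\xi$ that meets a safe cell either stays in its cluster or passes $s^{3/2}$ dividers. By Lemma \ref{l.composition}, it is accordingly short or long at scale $m'$.

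Fix a cell $y$. Apply Lemma \ref{l.matrix} to the numbers $Y_x=c(y,x)\one\{x\text{ safe}\}$, $x\ne y$, with $\tau=\bar c$. This shows that $y$ has contact at most $s^{-19}m$ with other unsafe cells. A strand of $\omega'$ of length at most $m'$ meets at most $s^2$ cells. Its contact with the medium loops that $\omega'$ shares with $\omega\cup\xi$, other than its own, is thus at most $s^2(s^{-19}m+h^9\bar c)$. Here the second term accounts for contact inside a cell. There are at most $4\sqrt\lambda$ other medium loops, and by the new (H2) each contributes at most $2h'^4\eta'm'$. This proves (H3).

\smallskip\noindent\emph{Survivors.} Call an untouched block \emph{disturbed} if it lies within distance $2L'$, along a loop of $\omega\cup\xi$, of a foot of a bridge at which $\omega'$ differs. At most $s^2$ blocks are disturbed. A block that is untouched, safe, free of new marks and undisturbed survives. The first three properties hold together with probability at least $1-3\lambda/h$, which gives the last assertion of the proposition. Also, a new block contains a strand of $\omega\cup\xi$ of length $m'/\lambda$. By Lemma \ref{l.composition},
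\begin{equation}\label{e.many}
\text{each new block meeting $B'$ contains at least $s/(2\lambda^2)$ survivors.}
\end{equation}

For $f\in\mathcal H$, define
\[
g_i=\frac1{d_i}\sum_{j\ne i}c(i,j)f_j,\qquad X_i(f)=\frac1m\sum_{j\ne i}c(i,j)(f_j-g_i)^2.
\]
The mean $g_i$ minimises the last sum. So \eqref{e.weights} gives, with $\tau=s^{-490}$,
\begin{equation}\label{e.smooth}
X_i(f)\le\tau\cE(f),\quad g_i^2\le\tau\cE(f),\quad\sum_iX_i(f)\le2\cE(f),\quad\|f-g\|^2\le4h\,\cE(f).
\end{equation}
Apply Lemma \ref{l.matrix} with $\mathcal Q=\cE$, taking $Y_i=X_i$ if $i$ is untouched, safe and free of new marks, and $Y_i=0$ otherwise. Disturbed blocks contribute at most $s^2\tau\cE$. Hence w.o.p.
\begin{equation}\label{e.loss}
\sum_{i\text{ not a survivor}}X_i(f)\le\tfrac12\cE(f)\qquad\text{for all }f\in\mathcal H.
\end{equation}
If $f$ is the indicator of a block $j$, then $X_i(f)=(1-o(1))c(i,j)/m$ for $i\ne j$. So $j$ has contact with a survivor, and (2) is proved.

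Given $f'$, let $f\in\mathcal H$ minimise $\cE$ among the functions that agree with $f'$ on survivors. At each block where $f$ is unconstrained, $f_i=g_i$. So the pairs involving a block that is not a survivor contribute to $\cE(f)$ at most the left side of \eqref{e.loss}. Pairs of survivors contribute at most $s\cE'(f')$. This proves (3).

\smallskip\noindent\emph{The Hardy inequality.} Let $s_0=\lfloor s/h^6\rfloor$ and $0\le k\le s_0$. Call a block $j$ \emph{$k$-fine} if the first $s^{3/2}$ steps from $j$ are clean, the blocks $j$ and $U^{k+1}j$ are untouched, and the first $k+2$ clusters carry no new mark. Consider the quadratic forms on $\mathcal H$ given by
\[
F_k(f)=\sum_{j\ k\text{-fine}}(g_j-g_{U^{k+1}j})^2,\qquad T_k(f)=\sum_{j,j'}Q^k(j^+,j')(g_j-g_{j'})^2.
\]
To bound $\E F_k$ from below we may use the free chain, by Lemma \ref{l.explore} (4). Given simple clusters, the condition on marks has probability at least $\frac12$. Without that condition and cleanliness, the expected sum is at least $T_k/2$. By the Cauchy--Schwarz inequality along the trajectory and Lemma \ref{l.explore} (3), trajectories that are not clean contribute at most $s^{-97}\cE_1(g)$. Hence $\E F_k\ge T_k/4-s^{-97}\cE_1(g)$. Since $\cE_k(g)\le T_k+T_0$, we obtain
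\[
\mathcal M:=\max_{1\le k\le s_0}\cE_k(g)\le9\max_{0\le k\le s_0}(\E F_k)(f).
\]
By Lemma \ref{l.matrix} and \eqref{e.smooth}, w.o.p.\ $\E F_k\le2F_k+\cE$ as quadratic forms.

Now let $f$ be the function constructed from $f'$. If $j$ is $k$-fine and undisturbed, then $j$ and $U^{k+1}j$ survive in the same new block, so $f$ takes the same value at both. Therefore $F_k(f)\le4\|f-g\|^2+4s^2\tau\cE(f)$, and
\begin{equation}\label{e.M}
\mathcal M\le Ch\,\cE(f).
\end{equation}

Put $\phi=s_0^{-1}\sum_{k<s_0}Q^kg$. By Jensen's inequality $\|g-Q^kg\|^2\le2\mathcal M$ for $k\le s_0$, so $\|g-\phi\|^2\le2\mathcal M$. Moreover
\[
s_0\,\cE_1(\phi)=\langle\phi,g-Q^{s_0}g\rangle=\cE_{s_0}(g)+\langle\phi-g,g-Q^{s_0}g\rangle\le3\mathcal M.
\]
Apply (H4) and \eqref{e.elliptic} to $\phi$, and use \eqref{e.smooth} and \eqref{e.M}. For every set $A$ of old blocks, we find that
\[
\|f\one_A\|^2\le Ch\bigl(1+h^7s^{-1}\Theta(|A|)\bigr)\cE(f).
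\]
Given a set $A'$ of $k$ new blocks meeting $B'$, let $A$ consist of $\lceil s/(2\lambda^2)\rceil$ survivors from each, as \eqref{e.many} allows. By (3),
\[
\|f'\one_{A'}\|^2\le C\lambda^2h\bigl(1+h^8s^{-1/4}(k/N)^{3/4}\bigr)\cE'(f').
\]
Since $s^{1/4}=h^{25}$, $N'=Nh$ and $h'=h\lambda^{100}$, the factor is at most $\Theta'(k)/\log m'$. This completes (1).
\end{proof}

\subsection{The induction}

Give the bridges independent uniform labels in $[0,1]$. Let $\omega_k$ consist of those with label greater than $1/(h_km_k)$, and equip it with marks at scale $m_k$. Then $\omega_{k+1}\setminus\omega_k$ is a process $\xi$ as in Proposition \ref{p.step}. We will choose constants $10\le a\le b$, depending only on $G$.

\begin{defn}[Good vertex]
Put $r=m^a$ and $R=m^b$. A vertex $v$ is \emph{good} at scale $m$ if the configuration is very healthy in $B(v,R)$, some block meets $B(v,\sqrt r/2)$, and any two blocks meeting $B(v,\sqrt r)$ are joined by a chain of blocks meeting $B(v,r)$ in which consecutive blocks have contact at least $r^{-10d}$.
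\end{defn}

This event depends only on the bridges and marks above $B(v,2R)$. Let $\osc_\rho(f,v)$ be the oscillation of $f$ over the blocks that meet $B(v,\rho)$. Below, exponents denoted by $C$ or $C_1$ depend only on $G$, and not on $a$ or $b$.

\begin{lemma}\label{l.glue}
Let $b$ be large in terms of $a$. Suppose that all vertices of $B(o,4X)$ are good, where $X\ge R$. Then the configuration is healthy in $B(o,2X)$. For $f$ supported on blocks meeting that ball, and $r\le\rho\le X/2$,
\begin{equation}\label{e.osc}
\sum_v\osc_\rho(f,v)^2\le\rho^C\cE(f).
\end{equation}
\end{lemma}

\begin{proof}
Two blocks meeting $B(v,\rho)$ are joined by a chain of at most $\rho^C$ blocks meeting $B(v,2\rho)$, with contacts at least $r^{-10d}$. The Cauchy--Schwarz inequality gives \eqref{e.osc}.

Only (H4) remains to be checked. Let $f$ be supported on $k$ blocks. Apply \eqref{e.fk} to the function whose value at $v$ is the maximum of $|f|$ over blocks meeting $B(v,r)$. With \eqref{e.osc}, this gives $\|f\|^2\le r^Ck^{2/3}\cE(f)$. If $k\ge\sqrt R$ and $b$ is large, the factor is at most $\Theta(k)/\log m$. If $k<\sqrt R$, split the support into its components under positive contact. Each lies in a ball of radius $R$ about a good vertex, so the same bound holds. Now use Lemma \ref{l.hardy}.
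\end{proof}

\begin{lemma}\label{l.base}
At scale $m=m_0$, a given vertex is good for $\omega_0$ w.o.p.
\end{lemma}

\begin{proof}
All loops have length at least $\beta=m^2$, so all are long and (H3) is trivial. Strands shorter than $\beta$ are random walk trajectories. The bound on bridges crossed and (H1) are therefore Poisson estimates. By Lemma \ref{l.two} and \eqref{e.fk}, two trajectories spend a bounded expected time on adjacent poles, wherever they start. By the Markov property, w.o.p.\ any two disjoint strands of length at most $\lambda m$ have contact at most $\lambda$. This gives (H2).

Let $f$ be supported on $k$ blocks. Every $d_i$ is at least $m$, so $\|f\|^2\le2\cE(f)$ if $k\le\sqrt m$. At each height, $f$ defines a function on $V$ supported on at most $k$ vertices. Integrating \eqref{e.fk} over heights gives $\|f\|^2\le Ck^{2/3}\cE(f)$. For $k\ge\sqrt m$ we have $k^{2/3}\le(k/N)^{3/4}$, because $N=m^{1/100}$. By Lemma \ref{l.hardy}, the configuration is very healthy.

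W.o.p.\ there are at most $r^{d+1}$ feet and marks above $B(v,2r)$. Each unit interval of heights then has a subinterval of length $r^{-d-2}$ free of them. At such heights, all blocks above $B(v,r)$ are joined by chains of the required kind. W.o.p.\ each slab of height two above $B(v,r)$ has fewer than $|B(v,r/2)|$ marks, so successive subintervals share a block. This gives the connectivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.three} (3)]
The constant $a$ is fixed below in terms of $G$ alone, and $b$ is then given by Lemma \ref{l.glue}. Choose $J$ so that $\sqrt{\lambda_{k+J-1}}\ge m_k^{2bd}$, and then $p$ so that $|B(4m_{k+J}^b)|\le m_k^{p/2}$. These are conditions on exponents and do not depend on $k$. We claim that, if $\beta$ is large,
\begin{equation}\label{e.good}
\P(o\text{ is not good for }\omega_k\text{ at scale }m_k)\le m_k^{-p}\qquad\text{for }k=0,J,2J,\dots.
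\end{equation}
Lemma \ref{l.base} covers $k=0$. Assume the bound for $k$, and put $m=m_k$, $M=m_{k+J}$ and $X=M^b$.

As long as some $v\in B(o,4X)$ is not good, resample the bridges of $\omega_k$ and the marks above $B(v,2m^b)$. As in \cite{MT10}, resampling after conditioning on such an event restores the original law. So a prescribed sequence of $l$ vertices is selected with probability at most $m^{-pl}$, and the procedure lasts $l$ rounds with probability at most $m^{-pl/2}$. For a suitable fixed $l$, this is at most $M^{-p}/2$. Otherwise we obtain a configuration $\omega^*$ in which all vertices of $B(o,4X)$ are good. W.o.p.\ it differs from $\omega_k$ in at most $m^{2bd}$ bridges.

By Lemma \ref{l.glue}, $\omega^*$ is healthy in $B(o,2X)$. Add the later bridges to it, applying Proposition \ref{p.step} $J$ times. In the last application we take $\omega'=\omega_{k+J}$, as the choice of $J$ permits. We conclude that w.o.p.\ $\omega_{k+J}$ is very healthy in $B(o,X)$. By part (2) of that proposition, every vertex of $B(o,X)$ is within distance $M^4$ of a block at scale $M$. By parts (2) and (3), and \eqref{e.osc} for $\omega^*$, every $f$ supported on such blocks meeting $B(o,X)$ satisfies
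\begin{equation}\label{e.osc2}
\sum_{v\in B(o,X/2)}\osc_{2M^4}(f,v)^2\le M^C\cE(f).
\end{equation}

It remains to prove the connectivity at scale $M$. Put $r=M^a$. If it fails, the blocks meeting $B_r$ split into two classes, both meeting $B_{\sqrt r}$, with all contacts between the classes less than $r^{-10d}$. Let $V_i$ be the set of vertices within distance $M^4$ of class $i$. These two sets cover $B_{r/2}$. Put $n(x)=\min_i|V_i\cap B_x|$, and call $v$ \emph{mixed} if $B(v,2M^4)$ meets both classes.

Let $\sqrt r\le x\le r/20$. By \eqref{e.iso}, $n(x)$ is at most $Cx$ times the number of mixed vertices in $B_{3x}$. Let $\chi$ be a function of the distance of a block from $o$ which is one up to $4x$, zero from $5x$ on, and linear in between. Let $f$ equal $\chi$ on class $i$ and zero elsewhere. Each mixed vertex in $B_{3x}$ contributes one to \eqref{e.osc2}, while $\cE(f)\le M^Cx^{-2}|V_i\cap B_{10x}|+r^{-3}$. Therefore
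\[
n(x)\le M^{C_1}\bigl(x^{-1}n(10x)+r^{-2}\bigr).
\]
Fix $a=\max\{10,4C_1\}$. Then $n(x)\le r^{-1/4}n(10x)+r^{-1}$. Iterating $4d+4$ times gives $n(\sqrt r)<1$, a contradiction. This proves \eqref{e.good}.

With probability at least $1-m_k^{-p/2}$, no resampling is needed above. In that case the intermediate configurations are $\omega_k,\dots,\omega_{k+J}$ themselves. So, with probability $1-o(1)$ as $\beta\to\infty$, every $\omega_k$ is healthy in $B(o,m_k^6)$. Fix a point on the pole of $o$. It lies in a block at scale $m_0$. By the last assertion of Proposition \ref{p.step}, with probability at least $1-o(1)-4\sum_k\lambda_k/h_k$ its block survives at every stage. These blocks are then nested, so each is a strand of every later $\omega_k$, and hence of $\omega$. Their lengths tend to infinity. The loop through the point is therefore infinite with probability $1-o(1)$.
\end{proof}

\end{document}
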